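\documentclass[12pt]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Var}{\mathcal{V}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{exam}[theorem]{Example}

\numberwithin{equation}{section}

\begin{document}

\title[Makarov's Law from Two Sides]{Harmonic Measure from Two Sides and Makarov's Law of the Iterated Logarithm}
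\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every Jordan curve the constant in Makarov's law of the iterated logarithm for the interior is at most $\sqrt{1-1/\alpha}$, where $\alpha$ is the local exponent of the exterior harmonic measure with respect to the interior one. The bound is sharp to first order at $\alpha=1$. We also obtain the corresponding bound for the asymptotic variance. On quasicircles we prove the conjectured bound for the two-sided multifractal spectrum to second order at interior exponent $1$.
\end{abstract}
\maketitle

\section{Introduction}

This paper compares the harmonic measures $\omega^+$ and $\omega^-$ of the interior $\Omega^+$ and the exterior $\Omega^-$ of a Jordan curve $\Gamma\subset\CC$. Informally, our question is this. How rough can a boundary be, if we know how much its two harmonic measures disagree? The case of no disagreement is well understood. Bishop, Carleson, Garnett and Jones \cite{BCGJ} proved that $\omega^+\perp\omega^-$ unless $\Gamma$ has tangents on a set of positive length. In $\RR^n$, the blow-up analysis of Kenig and Toro \cite{KT}, Kenig, Preiss and Toro \cite{KPT} and Badger \cite{B} describes the boundary of a 2-sided NTA domain with $\omega^+\ll\omega^-\ll\omega^+$. Azzam, Mourgoglou, Tolsa and Volberg \cite{AMTV} then showed that mutual absolute continuity forces rectifiability. On a fractal boundary, however, the two measures usually differ by a power of the scale, and these theorems give no estimate for that power. In the plane we prove such an estimate, with the best constant and with no assumption on the curve.

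To measure disagreement at $Q\in\Gamma$, set
\begin{equation}\label{defalpha}
\alpha(Q)=\limsup_{J\ni Q,\ \omega^+(J)\to0}\frac{\log\omega^-(J)}{\log\omega^+(J)},
\end{equation}
where $J$ runs over subarcs of $\Gamma$. The exponent does not depend on the poles, and $1\leq\alpha\leq\infty$ at $\omega^+$-a.e.\ point by the Borel--Cantelli lemma. If $\omega^+\ll\omega^-$, then $\alpha=1$ at $\omega^+$-a.e.\ point. If $\Gamma$ is a quasicircle, that is, if $\Omega^+$ is 2-sided NTA, then $\alpha(Q)$ is the upper local dimension of $\omega^-$ at $\omega^+$-a.e.\ $Q$.

To measure roughness, let $\varphi:\DD\to\Omega^+$ be a conformal map. The real part of $\log\varphi'$ compares $\omega^+$ with length, and the imaginary part records the twisting of $\Gamma$. Makarov \cite{M85} proved that
\begin{equation}\label{defLIL}
\mathcal{C}(\varphi(\zeta))=\limsup_{r\uparrow1}\frac{|\log\varphi'(r\zeta)|}{\sqrt{\log\frac1{1-r}\,\log\log\log\frac1{1-r}}}
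\end{equation}
is bounded by an absolute constant for a.e.\ $\zeta\in\partial\DD$. Hedenmalm and Kayumov \cite{HK} brought the constant below $1.24$. After the proof of Brennan's conjecture in \cite{O}, Binder, Ivrii, Prause and Smirnov \cite{BIPS} established the bound $B(t)\leq t^2/4$, $|t|\leq2$, for the integral means spectrum of bounded conformal maps. This corresponds to the constant $1$. All of these estimates look at one side of the curve. Our main result shows what the other side contributes.

\begin{theorem}\label{MainThm}
Let $\Gamma\subset\CC$ be any Jordan curve. Then
\begin{equation}\label{main}
\mathcal{C}(Q)^2+\frac1{\alpha(Q)}\leq1\quad\text{for $\omega^+$-a.e.\ }Q\in\Gamma.
\end{equation}
\end{theorem}

Read in one direction, (\ref{main}) improves Makarov's law wherever $\alpha$ is finite, and it gives $\mathcal{C}=0$ wherever $\omega^+$ and $\omega^-$ agree up to subpolynomial factors. Read in the other direction, it is a quantitative singularity theorem: fluctuations of size $\mathcal{C}$ force $\omega^-(J)\leq\omega^+(J)^{p}$ on arbitrarily small arcs $J\ni Q$, for every $p<1/(1-\mathcal{C}^2)$.

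There is also an averaged form. For each $N$ divide $\Gamma$ into arcs $J_{N,1},\dots,J_{N,N}$ of equal $\omega^+$ measure, with pole at $\varphi(0)$. Set
\begin{equation}
\overline\alpha=\limsup_{N\to\infty}\frac{1}{N\log N}\sum_{j=1}^N\log\frac1{\omega^-(J_{N,j})},\qquad
\sigma^2=\limsup_{r\uparrow1}\frac{\int_0^{2\pi}|\log\varphi'(re^{ix})|^2dx}{2\pi\log\frac1{1-r}}.
\end{equation}
Then $\overline\alpha\geq1$ by Jensen's inequality, and $\sigma^2$ is McMullen's asymptotic variance \cite{Mc}. For recent work on its maximal size, see \cite{H}.

\begin{theorem}\label{VarThm}
For every Jordan curve, $\sigma^2+1/\overline\alpha\leq1$.
\end{theorem}

Both inequalities are suggested by a conjecture on the two-sided multifractal spectrum. Let $\Gamma(a,\beta)$ be the set of $Q\in\Gamma$ at which
\begin{equation}
\lim_{r\downarrow0}\frac{\log\omega^+(B(Q,r))}{\log r}=a\quad\text{and}\quad\lim_{r\downarrow0}\frac{\log\omega^-(B(Q,r))}{\log r}=\beta.
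\end{equation}
The conjecture, which we recall as being due to Prause, asserts that when $a\beta>1$,
\begin{equation}\label{conj}
\dim_H\Gamma(a,\beta)\leq\frac{2a\beta-a-\beta}{a\beta-1}=a-\frac{\beta}{a\beta-1}(a-1)^2.
\end{equation}
Letting $\beta\to\infty$ gives $2-1/a$, the bound dual to $B(t)\leq t^2/4$. We have not been able to prove (\ref{conj}) in full. We prove it to second order at $a=1$, for every $\beta>1$ and for quasicircles of arbitrarily large distortion.

\begin{theorem}\label{SpecThm}
Let $\Gamma$ be a quasicircle and let $\beta>1$. There is $C=C(\Gamma,\beta)$ such that for all $a$ sufficiently close to $1$,
\begin{equation}
\dim_H\Gamma(a,\beta)\leq a-\frac{\beta}{\beta-1}(a-1)^2+C|a-1|^{15/7}.
\end{equation}
\end{theorem}

\begin{exam}
Let $\Gamma$ be the Julia set of $z^2+c$ with $c$ small. Apply an inversion, so that the basin of infinity becomes $\Omega^+$. Then $\omega^+$ is the measure of maximal entropy, $\mathcal{C}=\sigma$ a.e.\ \cite{PUZ}, and both terms in (\ref{main}) can be expanded by the thermodynamic formalism \cite{R}, \cite{Mc}.

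The map $f$ with $f(\zeta^2)=f(\zeta)^2+c$ satisfies
\[
\log f'(\zeta^2)-\log f'(\zeta)=\log\frac{f(\zeta)}\zeta=-c\sum_{k\geq1}2^{-k}\zeta^{-2^k}+O(|c|^2).
\]
The series is cohomologous to $\zeta^{-2}$, so $\sigma^2=|c|^2/\log2+O(|c|^3)$. On the other side the dynamics is conjugate to $B(z)=z(z+m)/(1+\overline mz)$ with $m=2c+O(|c|^2)$. On the circle, $\log|B'|=\log2-\re(\overline mz)+O(|c|^2)$. The pressure $p(s)$ of $-s\log|B'|$ therefore has $p(0)=\log2$, $p(1)=0$ and $p''=2|c|^2+O(|c|^3)$. Hence a.e.
\[
\alpha=\overline\alpha=-p'(0)/\log2=1+|c|^2/\log2+O(|c|^3).
\]
Thus $\mathcal{C}^2/(1-1/\alpha)\to1$ as $c\to0$. The coefficients of $\mathcal{C}^2$ and $\sigma^2$ in Theorems \ref{MainThm} and \ref{VarThm} cannot be increased. We do not claim that equality occurs for any fixed $\alpha>1$. \hfill$\dashv$
\end{exam}

Here is an outline of the paper. In \S2 we fix notation and list the classical facts about univalent functions that we need.

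The two halves of the argument are in \S3 and \S4. To a conformal map we attach a function $\rho$ on the complement of its image. Roughly, $\rho(\xi)$ is the largest value of the Green function divided by the squared distance to $\xi$. In \S3 we show that the variance of the logarithm of the derivative and the integral of $\rho$ add up to at most the number of scales. The proof counts critical points, a method introduced in \cite{O} and developed in \cite{BIPS}. The point here is to retain the contribution of the complement. In \S4 we bound that contribution from below, with the sharp constant, in terms of the boundary correspondence alone. This is the main new step. We extend the correspondence to a map whose complex derivative is exactly a Poisson integral, and we apply Stokes' theorem on its graph.

In \S5 we combine the two halves into an inequality at a fixed scale, with absolute constants and arbitrary poles, and deduce Theorem \ref{VarThm}. In \S6 we move the poles toward the curve to localize the inequality, and prove Theorems \ref{MainThm} and \ref{SpecThm}. Our methods are planar. For $n\geq3$ even Makarov's dimension theorem fails \cite{W}.

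\section{Function Theory Ingredients}

Unless we say otherwise, $C$ and $c$ denote positive absolute constants, and the constants in $O(\cdot)$ are absolute. The facts used without a reference may be found in \cite{P}.

The class $\mathcal{S}$ consists of the univalent maps $\psi(z)=z+O(z^2)$ of $\DD$. The class $\Sigma$ consists of the univalent maps $f(\zeta)=\zeta+O(1/\zeta)$ of $\{|\zeta|>1\}$. For $f\in\Sigma$ let $K$ be the complement of the image. Then $K\subset\{|\xi|\leq2\}$ and $|f(\zeta)-\zeta|\leq3$.

We work on a cylinder. Put $\TT=\RR/2\pi\ZZ$, and for $z=x+iy$ with $x\in\TT$, $y>0$ write
\begin{equation}
\zeta=e^{-iz},\qquad F(z)=f(\zeta),\qquad P=F''/F'.
\end{equation}
Throughout, $0<\varepsilon\leq1/4$ and $L=\log(1/\varepsilon)$. Define
\begin{equation}
v(\varepsilon)=\frac1{2\pi}\int_\TT|\log f'(e^{\varepsilon+ix})|^2dx,
\end{equation}
where $\log f'(\infty)=0$.

\begin{lemma}\label{LP}
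If $f\in\Sigma$, then $|P|\leq C(1+1/y)$ and
\begin{equation}
v(\varepsilon)=\frac2\pi\int_\varepsilon^1\int_\TT(y-\varepsilon)|P|^2\,dx\,dy+O(1).
\end{equation}
\end{lemma}

\begin{proof}
The first claim is Koebe's distortion theorem. The $z$-derivative of $\log f'(\zeta)$ is $P+i$, so Parseval's identity gives $v(\varepsilon)=\frac2\pi\iint_{y>\varepsilon}(y-\varepsilon)|P+i|^2$. Since $P+i$ vanishes at $\zeta=\infty$, the Schwarz lemma gives $|P+i|\leq Ce^{-y}$ for $y\geq1$. For $y\leq1$ we have $|P+i|^2=|P|^2+O(1/y)$.
\end{proof}

For $\xi\in K$ let
\begin{equation}\label{defLambda}
\Lambda(z,\xi)=\log\frac{f(\zeta)-\xi}{\zeta},
\end{equation}
with the branch that vanishes at $\zeta=\infty$. This function is jointly continuous, and it is holomorphic in $(z,\xi)$ when $\xi$ is interior to $K$. The growth theorem, applied to $1/(f(1/\cdot)-\xi)\in\mathcal{S}$, and the Borel--Carath\'eodory inequality give
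\begin{equation}\label{Lambdabounds}
2\log(1-e^{-y})\leq\re\Lambda\leq\log4,\qquad |\Lambda|\leq C\quad\text{if }y\geq1/4.
\end{equation}

To pass between $\mathcal{S}$ and $\Sigma$ we use the following bound on logarithmic coefficients.

\begin{theorem}[\cite{DL}]\label{DLthm}
If $\psi\in\mathcal{S}$ and $\log(\psi(z)/z)=2\sum\gamma_kz^k$, then $\sum|\gamma_k|^2\leq\pi^2/6$.
\end{theorem}

Finally, let $\varphi$ be univalent in $\DD$ and $b=\log\varphi'$. Then $(1-|z|^2)|b'|\leq6$, so $b$ is Lipschitz in the hyperbolic metric. Write $|I|$ for the normalized length of $I\subset\partial\DD$, and $I_n(x)$ for the dyadic arc of length $2^{-n}$ that contains $x\in\partial\DD$. If an arc $I$ has center $x$, put $z_I=(1-|I|)x$.

\begin{lemma}[\cite{M90}]\label{Bloch}
For each dyadic arc $I$, the mean of $b(r\,\cdot)$ over $I$ has a limit $M_I$ as $r\uparrow1$, and $|M_I-b(z_I)|\leq C$. Hence $M_n(x)=M_{I_n(x)}$ is a martingale with $|M_{n+1}-M_n|\leq C$.
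\end{lemma}

\section{An Inequality for Critical Values}

Fix $f\in\Sigma$. On the cylinder $\{y>\varepsilon\}$ we use the weight
\begin{equation}
s(y)=\frac{(y-\varepsilon)^2}{y},\qquad q=\frac{s'}{s}=\frac{y+\varepsilon}{y(y-\varepsilon)}.
\end{equation}
Note that $y-2\varepsilon\leq s\leq y$ and that $\log s$ is concave. Set
\begin{equation}
V_\xi(z)=\frac{s(y)}{|F(z)-\xi|^2}\quad(\xi\in\CC),\qquad \rho(\xi)=\sup_{y>\varepsilon}V_\xi(z)\quad(\xi\in K).
\end{equation}
The goal of this section is the next estimate.

\begin{prop}\label{upper}
For every $f\in\Sigma$,
\begin{equation}
v(\varepsilon)+\frac2\pi\int_K\rho\,dA\leq L+C.
\end{equation}
\end{prop}

We first locate the critical points of $V_\xi$. Let $g=\partial_z\log s=-iq/2$ and $G=F-F'/g$, and let $J_G=|G_z|^2-|G_{\bar z}|^2$ be the Jacobian of $G$. Since $\partial_z\log V_\xi=g-F'/(F-\xi)$, a point $z$ with $F(z)\neq\xi$ is critical for $V_\xi$ if and only if $G(z)=\xi$. The critical value is then $V(z):=s|g|^2/|F'|^2$.

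\begin{lemma}\label{jacobian}
If $G(z)=\xi$, the Hessian determinant of $\log V_\xi$ at $z$ has the sign of $-J_G(z)$. Moreover, on each range $\varepsilon<y\leq y_1$,
\begin{equation}\label{VJ}
-VJ_G=\frac1{4y}-(y-\varepsilon)|P|^2+O(\varepsilon/y^2),
\end{equation}
with a constant depending only on $y_1$.
\end{lemma}

\begin{proof}
Let $\ell=\log V_\xi$. At the critical point, $\ell_{z\bar z}=g_{\bar z}$ and $\ell_{zz}=g_z+g^2-gP$. Differentiating $G$ gives $G_z=F'\ell_{zz}/g^2$ and $G_{\bar z}=F'\ell_{z\bar z}/g^2$. The Hessian determinant is $4(\ell_{z\bar z}^2-|\ell_{zz}|^2)$, which proves the first claim.

Put $m=s''/s'$, so that $q'=q(m-q)$. Since $g_{\bar z}=q'/4=-g_z$, we get $|\ell_{z\bar z}/g|=|m-q|/2$ and $\ell_{zz}/g=-(P+im/2)$. Therefore
\[
-VJ_G=s\left(\frac{(m-q)^2}4-\Big|P+\frac{im}2\Big|^2\right)=\frac{sq^2}4-\frac{s''}2-s|P|^2-sm\im P.
\]
Here $sq^2=(y+\varepsilon)^2/y^3$, $s''=2\varepsilon^2/y^3$, $0\leq sm\leq2\varepsilon^2/y^2$ and $s=y-\varepsilon+O(\varepsilon)$. Now (\ref{VJ}) follows from the bound for $P$ in Lemma \ref{LP}.
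\end{proof}

We need to know how $G=f(\zeta)-2\zeta f'(\zeta)/q$ behaves at the two ends of the cylinder. As $y\downarrow\varepsilon$ we have $G-F\to0$. Since $1/q\leq y$, Cauchy's estimate shows that $G$ is bounded by an absolute constant on $\{y\leq1\}$. Since $1/q\geq y/3$ for $y\geq1$, we have $|G|\to\infty$ as $y\to\infty$, uniformly in $f$ and $\varepsilon$. So there are absolute constants $R>2$ and $y_1>1$ such that the disk $D=\{|\xi|<R\}$ satisfies
\begin{equation}\label{ends}
\{\varepsilon<y\leq1\}\subset G^{-1}(D)\subset\{\varepsilon<y\leq y_1\}.
\end{equation}

Call $\xi$ \emph{generic} if it is a regular value of $G$ and $\xi\notin F(\{y=\varepsilon\})$. By Sard's theorem a.e.\ $\xi$ is generic. For such $\xi$ the fiber $G^{-1}(\xi)$ is finite, and we put
\begin{equation}
\Pi(\xi)=-\sum_{G(z)=\xi}V(z)\sgn J_G(z).
\end{equation}

\begin{lemma}\label{morse}
If $\xi$ is generic, then $\Pi(\xi)\geq-1$. If also $\xi\in K$, then $\Pi(\xi)\geq\rho(\xi)-1$.
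\end{lemma}

\begin{proof}
The function $1/V_\xi$ is smooth on $\{y>\varepsilon\}$ and tends to infinity at both ends. Because $F$ is injective, it has $\delta\in\{0,1\}$ zeros, and a zero is a nondegenerate minimum. By Lemma \ref{jacobian}, its other critical points are nondegenerate, and its gradient has index $-\sgn J_G$ there. For every regular value $\tau>0$, the set $U_\tau=\{V_\xi\geq\tau\}$ is a compact surface with boundary. By the Poincar\'e--Hopf theorem its Euler characteristic is
\[
\chi(U_\tau)=\delta-\sum_{G(z)=\xi,\ V(z)>\tau}\sgn J_G(z).
\]
Integrating in $\tau$ gives
\begin{equation}\label{Pichi}
\Pi(\xi)=\int_0^\infty(\chi(U_\tau)-\delta)\,d\tau.
\end{equation}

Suppose that a boundary circle of a component of $U_\tau$ is contractible in the cylinder. Since $\log V_\xi$ is superharmonic, the disk that it bounds lies in $U_\tau$, and so the component is this disk. Any other component is an annulus that winds around the cylinder. Thus $\chi(U_\tau)\geq0$ for all regular $\tau$.

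Annuli do not occur when $\tau>1$. Indeed, $(f(\zeta)-\xi)/\zeta$ is holomorphic and equals $1$ at infinity. By the maximum principle, every Jordan curve around the cylinder contains a point where $|F-\xi|\geq e^y$, and there $V_\xi\leq ye^{-2y}<1$. Hence $\chi(U_\tau)\geq1$ for $1<\tau<\sup V_\xi$.

If $\delta=1$, then $\sup V_\xi=\infty$ and (\ref{Pichi}) gives $\Pi(\xi)\geq-1$. If $\delta=0$, as is the case on $K$, it gives $\Pi(\xi)\geq\sup V_\xi-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
By (\ref{VJ}) and (\ref{ends}), $VJ_G$ is integrable on $G^{-1}(D)$, and the part of this set where $y>1$ contributes $O(1)$. The area formula and Lemma \ref{LP} yield
\[
\int_D\Pi\,dA=-\int_{G^{-1}(D)}VJ_G\,dx\,dy=\frac\pi2\big(L-v(\varepsilon)\big)+O(1).
\]
By Lemma \ref{morse}, the left side is at least $\int_K\rho\,dA-\pi R^2$.
\end{proof}

\section{Extending the Boundary Correspondence}

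Assume now that $K$ is the closure of a Jordan domain, and let $f_-$ map $\DD$ conformally onto that domain. For $w=x+it$ with $x\in\TT$, $t>0$ put $\Phi(w)=f_-(e^{-i\overline w})$. This map is injective and \emph{anti}holomorphic. Both $F$ and $\Phi$ extend continuously to $\TT$, where they parametrize $\partial K$ with the same orientation.

We want to extend $F^{-1}\circ\Phi$ from $\TT$ to the cylinder. In \S6 it will be important that we may first alter this correspondence on a small set. So let $\gamma$ be any orientation preserving homeomorphism of $\partial K$, and define
\begin{equation}\label{defh}
h=(\gamma\circ F)^{-1}\circ\Phi:\TT\to\TT,\qquad\theta=\frac1{2\pi}\mathcal{L}^1\{x\in\TT:\gamma(F(x))\neq F(x)\}.
\end{equation}
Lift $h$ to an increasing homeomorphism of $\RR$ with $h(x+2\pi)=h(x)+2\pi$. Let $u>0$ be the Poisson integral of the measure $dh$ in the upper half-plane.

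\begin{defn}
The \emph{truncated energy} of $h$ is
\begin{equation}
\En(\varepsilon)=\frac1{2\pi}\int_0^1\int_\TT\frac{u^2}{tu+\varepsilon}\,dx\,dt\in(0,\infty].
\end{equation}
\end{defn}

The following extension is in the spirit of Beurling and Ahlfors \cite{BA}. We do not need it to be quasiconformal, or even injective.

\begin{lemma}\label{extension}
There is a smooth map $Z$ from $\{t>0\}$ to the cylinder such that
\begin{equation}
\im Z=tu+3\varepsilon,\qquad Z_w=u,\qquad|Z_{\bar w}|\leq u,
\end{equation}
and $Z(x+it)\to h(x)+3i\varepsilon$ uniformly as $t\downarrow0$.
\end{lemma}

\begin{proof}
Choose a holomorphic function $H$ on the half-plane so that $\re(H(w)-w)$ is the Poisson integral of the periodic function $h(x)-x$. Then $H'$ is periodic and $\re H'=u$. Since $h$ is uniformly continuous, $tH'\to0$ uniformly as $t\downarrow0$. Put
\[
Z=\re H+it\overline{H'}+3i\varepsilon.
\]
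Then $Z(w+2\pi)=Z(w)+2\pi$. Using $t=(w-\overline w)/2i$, we find $Z_w=(H'+\overline{H'})/2=u$ and $Z_{\bar w}=it\overline{H''}$. Finally, $t|H''|=t|\nabla u|\leq u$ by Harnack's inequality.
\end{proof}

\begin{prop}\label{lower}
For every $0<\lambda\leq1$,
\begin{equation}
\frac2\pi\int_K\rho\,dA\geq2\lambda(1-2\theta)L-\lambda^2\En(\varepsilon)-C.
\end{equation}
\end{prop}

\begin{proof}
With $\Lambda$ as in (\ref{defLambda}), consider the 1-form $\varpi=\Lambda(Z,\Phi)\,dZ$ on $\{t>0\}$. Since $\Lambda$ is holomorphic and $dZ\wedge dZ=0$, the derivative of $F$ does not appear in $d\varpi$. Since $\Phi$ is antiholomorphic, neither does $Z_{\bar w}$. In fact,
\[
d\varpi=-\frac{d\Phi\wedge dZ}{F(Z)-\Phi}=-\frac{u\,\Phi_{\bar w}}{F(Z)-\Phi}\,d\overline w\wedge dw.
\]
By Stokes' theorem, for $0<t_0<1$,
\begin{equation}\label{stokes}
\left|\int_{t=t_0}\varpi-\int_{t=1}\varpi\right|\leq2\int_0^1\int_\TT\frac{u\,|\Phi_{\bar w}|}{|F(Z)-\Phi|}\,dx\,dt.
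\end{equation}

On each horizontal circle the total variation of $Z$ is at most $2\int_\TT u\,dx=4\pi$. When $t=1$ we have $u\geq\tanh(1/2)>1/4$, so $|\int_{t=1}\varpi|\leq C$ by (\ref{Lambdabounds}). As $t_0\downarrow0$, the measures $dZ$ converge weakly to $dh$, and the integrand converges uniformly. After the substitution $a=h(x)$,
\[
\int_{t=t_0}\varpi\longrightarrow\int_\TT\Lambda\big(a+3i\varepsilon,\gamma(F(a))\big)\,da.
\]
The function $(f(e^{3\varepsilon}\zeta)-f(\zeta))/(e^{3\varepsilon}\zeta)$ is holomorphic in $\{|\zeta|>1\}$, continuous and zero-free on $\{|\zeta|\geq1\}$, and equal to $1-e^{-3\varepsilon}$ at infinity. Hence the mean of $\re\Lambda(a+3i\varepsilon,F(a))$ is $\log(1-e^{-3\varepsilon})=-L+O(1)$. By (\ref{Lambdabounds}), replacing $F(a)$ with $\gamma(F(a))$ increases this mean by at most $\theta(2L+C)$. Thus (\ref{stokes}) implies
\begin{equation}\label{flux}
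(1-2\theta)L-C\leq\frac1\pi\int_0^1\int_\TT\frac{u\,|\Phi_{\bar w}|}{|F(Z)-\Phi|}\,dx\,dt.
\end{equation}

Now $s(\im Z)\geq tu+\varepsilon$, so the definition of $\rho$ gives $|F(Z)-\Phi|^{-2}\leq\rho(\Phi)/(tu+\varepsilon)$. Therefore
\[
\frac{2\lambda}\pi\,\frac{u\,|\Phi_{\bar w}|}{|F(Z)-\Phi|}\leq\frac2\pi\rho(\Phi)|\Phi_{\bar w}|^2+\frac{\lambda^2}{2\pi}\,\frac{u^2}{tu+\varepsilon}.
\]
Multiply (\ref{flux}) by $2\lambda$, insert this bound, and substitute $\xi=\Phi(w)$ in the first term.
\end{proof}

\begin{remark}
If $K$ is a disk, $h$ is the identity and $\lambda=1$, then $v=0$, $\En=L+O(1)$, and Propositions \ref{upper} and \ref{lower} are both equalities up to $O(1)$. A loss of any constant factor in either one would leave (\ref{main}) with no rigidity at $\alpha=1$. \hfill$\dashv$
\end{remark}

\section{Cross Entropy Controls the Variance}

We return to a Jordan curve $\Gamma$ and a conformal map $\varphi:\DD\to\Omega^+$. Let $\omega^+$ have its pole at $\varphi(0)$, and let $\omega^-$ have any pole in $\Omega^-\cup\{\infty\}$. Put
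\begin{equation}
\Var_\varphi(\varepsilon)=\frac1{2\pi}\int_\TT\left|\log\frac{\varphi'(e^{-\varepsilon+ix})}{\varphi'(0)}\right|^2dx.
\end{equation}

\begin{defn}
Let $\gamma$ be an orientation preserving homeomorphism of $\Gamma$. The \emph{cross entropy} at resolution $\tau>0$ is
\begin{equation}
S(\tau)=\inf\sum_J\omega^+(J)\log\frac1{\omega^-(\gamma(J))},
\end{equation}
where the infimum is over all partitions of $\Gamma$ into finitely many arcs $J$ with $\omega^+(J)\leq\tau$.
\end{defn}

Note that $S$ is nonnegative and nonincreasing. The three theorems of the introduction all follow from the next inequality, in which $0\cdot\infty=0$.

\begin{theorem}\label{FixedScale}
Let $\theta=\omega^+\{Q:\gamma(Q)\neq Q\}$. For $0<\varepsilon\leq1/4$, $0\leq\lambda\leq1$ and $A\geq4$,
\begin{equation}\label{fixed}
\Var_\varphi(\varepsilon)\leq(1-2\lambda+4\theta)L+\lambda^2\left[\Big(1+\frac4A\Big)S\Big(\frac\varepsilon{A^2}\Big)+\frac C\varepsilon\int_0^{\varepsilon/A}S(\tau)\,d\tau\right]+C\sqrt L.
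\end{equation}
\end{theorem}

\begin{proof}
Let $\psi=(\varphi-\varphi(0))/\varphi'(0)\in\mathcal{S}$, and add a constant to $1/\psi(1/\zeta)$ to obtain $f\in\Sigma$. This amounts to applying a M\"obius transformation that sends $\varphi(0)$ to infinity and $\Gamma$ to $\partial K$. Transport $\gamma$ and $\omega^\pm$ to $\partial K$, and choose $f_-$ so that $f_-(0)$ is the pole of $\omega^-$. Then $\omega^+$ and $\omega^-$ are the images of $dx/2\pi$ under $F$ and $\Phi$, and $\theta$ agrees with (\ref{defh}).

Since $\log f'(1/z)=\log\psi'(z)-2\log(\psi(z)/z)$, Theorem \ref{DLthm} gives $\Var_\varphi(\varepsilon)^{1/2}\leq v(\varepsilon)^{1/2}+C$. Proposition \ref{upper} gives $v(\varepsilon)\leq L+C$, so $\Var_\varphi(\varepsilon)\leq v(\varepsilon)+C\sqrt L$. By Propositions \ref{upper} and \ref{lower},
\[
\Var_\varphi(\varepsilon)\leq(1-2\lambda+4\theta)L+\lambda^2\En(\varepsilon)+C\sqrt L.
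\]
It remains to bound $\En(\varepsilon)$ by the bracket in (\ref{fixed}).

Fix $0<t\leq1$. Divide $\TT$ into $\lceil2\pi/t\rceil$ equal intervals $I_j$, and let $m_j$ be the mass of $I_j$ for the probability measure $\mu=dh/2\pi$. Set
\[
S_t(\tau)=\sum_j(m_j-2\tau)_+.
\]
An arc $J\subset\Gamma$ corresponds to the interval $\Phi^{-1}(\gamma(J))$, which has length $2\pi\omega^-(\gamma(J))$ and $\mu$ measure $\omega^+(J)$. Take a partition as in the definition of $S(\tau)$. Each $I_j$ overlaps at most two of the corresponding intervals without containing them. Hence $S_t(\tau)$ is at most the sum of $\omega^+(J)$ over those $J$ with $\omega^-(\gamma(J))\leq t$. Integrating in $t$ and taking the infimum over partitions,
\begin{equation}\label{St}
\int_0^1S_t(\tau)\frac{dt}t\leq S(\tau).
\end{equation}

Let $m=\varepsilon/A$. Call $I_j$ \emph{heavy} if $m_j>m$ and \emph{light} otherwise. At height $t$ write $u=u_1+u_2$, where $u_1$ and $u_2$ are the Poisson integrals of the heavy and light parts of $dh$. Then
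\begin{equation}\label{split}
\frac{u^2}{tu+\varepsilon}\leq\frac{u_1}t+\frac{u_2u}\varepsilon.
\end{equation}
A heavy interval satisfies $m_j\leq(1+4/A)(m_j-2m/A)$. Thus
\begin{equation}\label{heavy}
\frac1{2\pi}\int_\TT u_1\,dx\leq\Big(1+\frac4A\Big)S_t\Big(\frac\varepsilon{A^2}\Big).
\end{equation}
For the other term, use the semigroup property and the usual bound for the Poisson kernel. With $|j-k|$ denoting cyclic distance,
\[
t\int_\TT u_2u\,dx\leq C\sum_{I_j\text{ light}}\ \sum_k\frac{m_jm_k}{1+|j-k|^2}.
\]
If $I_j$ is light, then $m_jm_k\leq m_j\min(m_j,m)+m_k\min(m_k,m)$. Moreover $m_k\min(m_k,m)\leq8\int_0^m(m_k-2\tau)_+\,d\tau$ for every $k$. It follows that
\begin{equation}\label{light}
t\int_\TT u_2u\,dx\leq C\int_0^mS_t(\tau)\,d\tau.
\end{equation}
Insert (\ref{heavy}) and (\ref{light}) into (\ref{split}), integrate in $t$, and apply (\ref{St}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{VarThm}]
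Take $\gamma$ to be the identity, so that $\theta=0$. If $\overline\alpha=\infty$, use (\ref{fixed}) with $\lambda=0$. Otherwise the partitions $\{J_{N,j}\}$ with $N=\lceil1/\tau\rceil$ show that $S(\tau)\leq(\overline\alpha+o(1))\log(1/\tau)$ as $\tau\downarrow0$. With $A=L$, the bracket in (\ref{fixed}) is then at most $(\overline\alpha+o(1))L$. Hence $\sigma^2\leq1-2\lambda+\lambda^2\overline\alpha$, and we choose $\lambda=1/\overline\alpha$.
\end{proof}

\section{Fluctuations on Jordan Curves and Quasicircles}

We now turn Theorem \ref{FixedScale} into a bound for the conditional variances of the martingale in Lemma \ref{Bloch}. The passage from variances over long blocks of generations to the law of the iterated logarithm and to integral means follows Makarov \cite{M90} and Ivrii \cite{I}. The additional difficulty here is that $\omega^-$ need not be doubling with respect to $\omega^+$. This is what the homeomorphism $\gamma$ is for.

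Let $\nu(B)=\omega^-(\varphi(B))$ for $B\subset\partial\DD$. This probability measure has full support and no atoms. To \emph{flatten} $\nu$ on an arc is to replace it there by the multiple of length that has the same mass. Fix a complex number $e$ with $|e|=1$, and put $X_n=\re(eM_n)$. We write $\Exp_I$ for the mean over $I$ with respect to length.

\begin{lemma}\label{block}
Let $I$ be a dyadic arc of generation $n\geq1$ with $\nu(I)\leq1/2$. Let $T$ be an integer larger than an absolute constant, and let $T^3\leq N\leq\exp\sqrt T$. Let $\widetilde\nu$ be obtained by flattening $\nu$ on disjoint dyadic subarcs of $I$ of total length $\vartheta|I|$. Assume that
\begin{equation}\label{crude}
\widetilde\nu(I')\geq(|I'|/|I|)^N\nu(I)\quad\text{for every dyadic }I'\subset I.
\end{equation}
Then for $0\leq\lambda\leq1$,
\begin{equation}\label{blockeq}
\frac{2}{\log2}\,\Exp_I(X_{n+T}-X_n)^2\leq(1-2\lambda+4\vartheta)T+\lambda^2\,\Exp_I\log_2\frac{\nu(I)}{\widetilde\nu(I_{n+T}(\cdot))}+C\sqrt T\log N.
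\end{equation}
\end{lemma}

\begin{proof}
We apply Theorem \ref{FixedScale} with new poles. For $x_0\in I$ let $z_0=(1-|I|/N)x_0$ and $\mathsf m(z)=(z+z_0)/(1+\overline{z_0}z)$. The new conformal map is $\varphi\circ\mathsf m$. The new interior harmonic measure is the image under $\varphi$ of the Poisson measure $p$ of $z_0$, which has density at most $2N/|I|$.

Next uniformize the exterior by a disk, with the old pole at the origin. There $\varphi(I)$ becomes an arc $I^*$ with $|I^*|=\nu(I)$. Put the new exterior pole at $z_{I^*}$. The new harmonic measure $\omega_0^-$ satisfies
\begin{equation}\label{newpole}
\omega_0^-(\varphi(B))\geq c\,\nu(B)/\nu(I)\quad\text{for }B\subset I,\qquad\omega_0^-(\Gamma\setminus\varphi(I))\geq c.
\end{equation}

Define $\gamma$ as follows. It maps $\varphi(I)$ to itself, with $\omega^-(\gamma(\varphi(B)))=\widetilde\nu(B)$ for all $B\subset I$. It maps the complementary arc to itself, carrying the new interior harmonic measure to a multiple of $\omega_0^-$. If $\mathcal{B}$ is the union of the flattened arcs, then $\gamma$ fixes each point of $\varphi(I\setminus\mathcal{B})$. So $\theta\leq p(\mathcal{B})+p(I^c)$.

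Let $\tau_j=2N2^{-T-j}$ for $j\geq0$. To estimate $S(\tau_j)$, divide $I$ into dyadic arcs of generation $n+T+j$, and divide $I^c$ into $\lceil1/\tau_j\rceil$ arcs of equal $p$ measure. By (\ref{newpole}) and (\ref{crude}),
\begin{equation}\label{Sj}
S(\tau_j)\leq\int_I\log\frac{\nu(I)}{\widetilde\nu(I_{n+T+j}(x))}\,dp(x)+C(T+j)p(I^c)+C\leq CN(T+j).
\end{equation}
Take $A=N^2$ and $\varepsilon=A^2\tau_0$. Then $\varepsilon\leq1/4$ and $L=T\log2-O(\log N)$. Since $S$ is nonincreasing, the last bound in (\ref{Sj}) shows that the bracket in (\ref{fixed}) is at most $S(\tau_0)+C$. Consequently
\begin{equation}\label{localV}
\begin{split}
\Var_{\varphi\circ\mathsf m}(\varepsilon)\leq{}&(1-2\lambda+4p(\mathcal{B}))T\log2+\lambda^2\int_I\log\frac{\nu(I)}{\widetilde\nu(I_{n+T}(x))}\,dp(x)\\&+CTp(I^c)+C\sqrt T.
\end{split}
\end{equation}
The case $\lambda=0$ shows that $\Var_{\varphi\circ\mathsf m}(\varepsilon)\leq CT$.

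We compare the left side with the martingale. Let $b=\log\varphi'$, and for $x\in\partial\DD$ let $z(x)=\mathsf m(\exp(-\varepsilon)\,\mathsf m^{-1}(x))$. The function $\log(\mathsf m'/\mathsf m'(0))=-2\log(1+\overline{z_0}z)$ has bounded $H^2$ norm. Also $\int(b(z(x))-b(z_0))^2dp(x)=0$ by the mean value property. Hence
\[
\left(2\int\big(\re[e(b(z(x))-b(z_0))]\big)^2dp(x)\right)^{1/2}\leq\Var_{\varphi\circ\mathsf m}(\varepsilon)^{1/2}+C.
\]
The point $z(x)$ lies on the geodesic ray from $z_0$ to $x$, at hyperbolic distance $T\log2+O(\log N)$ from $z_0$. If $x\in I$, then $z_0$ is within distance $C\log N$ of $z_I$ and of $(1-|I|)x$. The distance between two geodesic rays with the same endpoint does not increase, so $z(x)$ is within distance $C\log N$ of $z_{I_{n+T}(x)}$. By Lemma \ref{Bloch}, $b(z(x))-b(z_0)=M_{n+T}(x)-M_n(x)+O(\log N)$ on $I$. Since $\log N\leq\sqrt T$,
\begin{equation}\label{localX}
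2\int_I(X_{n+T}-X_n)^2dp\leq\Var_{\varphi\circ\mathsf m}(\varepsilon)+C\sqrt T\log N.
\end{equation}

Finally, average (\ref{localV}) and (\ref{localX}) over $x_0\in I$. The average of the measures $p$ is a probability measure with density at most $1/|I|$, and it gives $I^c$ mass at most $C(\log N)/N$. So on $I$ it lies below normalized length, by a total mass of at most $C(\log N)/N$. As $(X_{n+T}-X_n)^2\leq CT^2$ and $N\geq T^3$, we obtain (\ref{blockeq}).
\end{proof}

We will use Freedman's inequality \cite{F} in the following form. If a martingale $Y$ starts at $0$, has increments bounded by $d$, and has predictable quadratic variation $\langle Y\rangle$, then for all $a,w>0$,
\begin{equation}\label{freedman}
\mathbb{P}\big(Y_k\geq a\text{ and }\langle Y\rangle_k\leq w\text{ for some }k\big)\leq\exp\left(-\frac{a^2}{2(w+da)}\right).
\end{equation}

\begin{proof}[Proof of Theorem \ref{MainThm}]
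Let $\ell_n(x)=-\log_2\nu(I_n(x))$, which is nondecreasing in $n$. Fix $\alpha>1$ and $C_0\geq0$, and let
\[
E=\{x\in\partial\DD:\ell_n(x)\leq\alpha n+C_0\text{ for all }n\}.
\]
Every $x$ with $\alpha(\varphi(x))<\alpha$ lies in such a set for some integer $C_0$. We will show that $\mathcal{C}(\varphi(x))^2\leq1-1/\alpha$ for a.e.\ $x\in E$. Letting $\alpha$ and $C_0$ run through countable sets then proves (\ref{main}) where $\alpha(Q)<\infty$. We treat $\alpha(Q)=\infty$ at the end.

Choose $n_1$ large, and put $T_k=\lceil n_k^{1/5}\rceil$ and $n_{k+1}=n_k+T_k$. Write $\Exp_k$ for conditional expectation with respect to the arcs of generation $n_k$. Fix $\kappa\geq1$ and set
\[
D_k=X_{n_{k+1}}-X_{n_k},\quad Y_k=\min(\ell_{n_{k+1}}-\ell_{n_k},\kappa T_k),\quad U_k=T_k\mathbf 1\{\ell_{n_{k+1}}-\ell_{n_k}>\kappa T_k\}.
\]

We first estimate one block. Let $I$ be an arc of generation $n=n_k$ that meets $E$, and write $T=T_k$. Call a dyadic arc $I'\subset I$ of generation $m$ \emph{deficient} if
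\[
\nu(I')<2^{-\alpha m-C_0},\qquad\text{or if}\qquad m\leq n+T\ \text{ and }\ \nu(I')<2^{-\kappa T}\nu(I).
\]
The arc $I$ itself is not deficient. Flatten $\nu$ on the maximal dyadic subarcs of $I$ that have a deficient child, and call their union $\mathcal{B}$. A deficient arc lies in $(I\setminus E)\cup\{U_k>0\}$, so
\begin{equation}\label{badmass}
\vartheta T\leq2\Exp_IU_k+2T|I\setminus E|/|I|.
\end{equation}
If a dyadic arc $I'\subset I$ is not strictly contained in a flattened arc, then it is not deficient and $\widetilde\nu(I')=\nu(I')$. Inside a flattened arc, $\widetilde\nu$ halves with each generation. Two things follow. First, $\widetilde\nu(I')\geq2^{-\alpha m-C_0}$ for all $I'\subset I$ of generation $m$, so (\ref{crude}) holds with $N=n^2$ when $n$ is large. Second,
\[
\log_2\frac{\nu(I)}{\widetilde\nu(I_{n+T}(x))}\leq Y_k(x)+T\mathbf 1_{\mathcal{B}}(x)\quad\text{for }x\in I.
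\]
Apply Lemma \ref{block} with $N=n^2$ and $\lambda=1/\alpha$. By (\ref{badmass}) and the Lebesgue density theorem, at a.e.\ point of $E$,
\begin{equation}\label{oneblock}
\frac2{\log2}\Exp_kD_k^2\leq(1-2\lambda)T_k+\lambda^2\Exp_kY_k+10\,\Exp_kU_k+o(T_k)\quad\text{as }k\to\infty.
\end{equation}

Now we sum over blocks. We have $0\leq Y_k,U_k\leq\kappa T_k$ and $\sum T_k^2/n_{k+1}^2<\infty$. By the strong law for martingales, $\sum_{j<k}(Y_j-\Exp_jY_j)=o(n_k)$ a.e., and the same holds for $U_j$. On $E$,
\[
\sum_{j<k}Y_j\leq\alpha n_k+C_0,\qquad\sum_{j<k}U_j\leq(\alpha n_k+C_0)/\kappa.
\]
Sum (\ref{oneblock}), and then let $\kappa\to\infty$ through the integers. Since $1-2\lambda+\lambda^2\alpha=1-1/\alpha$, we get
\begin{equation}\label{QV}
\limsup_{k\to\infty}\frac1{n_k}\sum_{j<k}\Exp_jD_j^2\leq w_0:=\frac{\log2}2\Big(1-\frac1\alpha\Big)\quad\text{a.e.\ on }E.
\end{equation}

Let $w>w_0$ and $q>1$. Consider the martingale $X_{n_k}-X_{n_1}$ over those $k$ with $n_k\leq q^j$. Its increments are at most $Cq^{j/5}$. By (\ref{freedman}), the probability that it reaches $q\sqrt{2wq^j\log j}$ while its quadratic variation is at most $wq^j$ is at most $j^{-q^2+o(1)}$. This is summable in $j$. Apply the Borel--Cantelli lemma and (\ref{QV}), and let $q\downarrow1$ and $w\downarrow w_0$. Since $X$ changes by $o(\sqrt n)$ within a block,
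\[
\limsup_{n\to\infty}\frac{X_n}{\sqrt{(n\log2)\log\log n}}\leq\sqrt{1-1/\alpha}\quad\text{a.e.\ on }E.
\]
Letting $e$ run through a countable dense subset of the circle gives the same bound for $|M_n|$. By Lemma \ref{Bloch}, $\log\varphi'(rx)=M_n(x)+O(1)$ when $2^{-n-1}<1-r\leq2^{-n}$. Thus $\mathcal{C}(\varphi(x))^2\leq1-1/\alpha$ a.e.\ on $E$.

It remains to show that $\mathcal{C}\leq1$ a.e. Take $\lambda=0$ in Lemma \ref{block}. Then the term involving $S$ in (\ref{fixed}) is absent, so the proof of the lemma goes through with $\gamma$ the identity, $\theta=0$, and no assumption (\ref{crude}). It gives $2\Exp_kD_k^2\leq(1+o(1))T_k\log2$ everywhere, and the last paragraph applies with $w_0=(\log2)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SpecThm}]
In this proof, constants may depend on $\Gamma$, $\varphi$ and $\beta$. We use standard properties of quasicircles \cite[Chapter 5]{P}. The measure $\nu$ is doubling. If $I$ is a dyadic arc and $Q\in J=\varphi(I)$, then $\diam J\approx|I||\varphi'(z_I)|$ and $\omega^\pm(J)\approx\omega^\pm(B(Q,\diam J))$.

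Take $e=1$ and $\lambda=1/\beta$. Let $t\neq0$ be small, and put $T=\lfloor|t|^{-1/3}\rfloor$ and $N=T^3$. By doubling, $0\leq\ell_{n+T}-\ell_n\leq CT$, and (\ref{crude}) holds with $\widetilde\nu=\nu$. On an arc $I$ of large generation $n$, set
\[
W=t(X_{n+T}-X_n)-\frac{t^2\log2}4\big((1-2\lambda)T+\lambda^2(\ell_{n+T}-\ell_n)\big).
\]
Then $|W|\leq C|t|T\leq1$, so $\exp W\leq1+W+W^2/2+|W|^3$. Since $X$ is a martingale, Lemma \ref{block} gives
\[
\Exp_I\exp W\leq1+Ct^2\sqrt T\log T+C|t|^3T^3\leq2^{\eta T},\qquad\text{where }\eta=C|t|^{15/7}.
\]
Iterate this bound, and note that $\exp(X_n)\approx(\diam J)/\omega^+(J)$ on $I$. Along an arithmetic progression of generations $n$ we obtain
\begin{equation}\label{partition}
\sum_J(\diam J)^t\,\omega^+(J)^{1-t+(1-2\lambda)t^2/4+\eta}\,\omega^-(J)^{\lambda^2t^2/4}\leq C(t),
\end{equation}
where $J$ runs over the images of the dyadic arcs of generation $n$.

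If $Q\in\Gamma(a,\beta)$, then as $n\to\infty$ the term of (\ref{partition}) with $J\ni Q$ equals $(\diam J)^{\mathsf d+o(1)}$, where
\[
\mathsf d=t+a\Big(1-t+\frac{(1-2\lambda)t^2}4+\eta\Big)+\frac{\beta\lambda^2t^2}4.
\]
Fix $\mathsf d'>\mathsf d$. Each $Q\in\Gamma(a,\beta)$ eventually lies in arcs $J$ for which $(\diam J)^{\mathsf d'}$ is at most the corresponding term. By (\ref{partition}), $\Gamma(a,\beta)$ is a countable union of sets of finite $\mathsf d'$-dimensional Hausdorff measure. Hence
\[
\dim_H\Gamma(a,\beta)\leq\mathsf d=a-t(a-1)+\frac{t^2}4\Big(1-\frac1\beta\Big)+O\big(t^2|a-1|+|t|^{15/7}\big).
\]
If $a\neq1$, choose $t=2\beta(a-1)/(\beta-1)$. If $a=1$, let $t\to0$.
\end{proof}

\begin{remark}
The obstacle to proving (\ref{conj}) for $a$ far from $1$ is visible in \S3. The count of critical points requires the weight of a critical point to be a monotone function of its critical value, for each fixed $\xi$. The measures that matter in (\ref{conj}) are tilted by powers of both $\omega^+$ and $\omega^-$. We can handle such a tilt only when it is nearly constant over a long block of scales. \hfill$\dashv$
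\end{remark}

\end{document}
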